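\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title[Non-uniqueness of stationary solutions in a slab]{Non-uniqueness of stationary solutions for the Boltzmann equation and the ellipsoidal BGK model in a slab}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that inflow data do not determine the stationary state of a gas in a slab. For the hard-sphere Boltzmann equation and every $N$, we construct smooth, compactly supported inflow data with at least $N$ non-negative classical solutions with Gaussian tails. The multiplicity persists under perturbation of the data, and the slab can be optically as thin as we please. The ellipsoidal BGK model also has arbitrarily many solutions for suitable data, and it can have two when each wall emits a single Maxwellian.
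\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the question of uniqueness for the stationary Boltzmann equation
\begin{equation}\label{BE}
v_1\frac{\partial f}{\partial x}=\frac1\kappa\big(Q^+(f,f)-\sigma_ff\big),\qquad x\in[0,1],\quad v\in\R^3,
\end{equation}
when the incoming particles are prescribed at both walls:
\begin{equation}\label{BC}
f(0,v)=f_L(v)\quad(v_1>0),\qquad f(1,v)=f_R(v)\quad(v_1<0).
\end{equation}
Here $\kappa>0$ is the Knudsen number. The molecules are hard spheres, so the collision frequency and the gain term are given by
\begin{equation}\label{Q}
\begin{split}
\sigma_f(v)&=\int_{\R^3}|v-v_*|f(v_*)dv_*,\\
\int_{\R^3}Q^+(f,g)\chi\,dv&=\iint_{\R^6}f(v)g(v_*)|v-v_*|\int_{\mathbb S^2}\chi(v')d\omega\,dvdv_*,
\end{split}
\end{equation}
where $v'=\frac12(v+v_*)+\frac12|v-v_*|\omega$ and $d\omega$ is the uniform probability measure. The kernel is not truncated in any way.

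We ask the same question for the ellipsoidal BGK (ES-BGK) model \cite{ALPP,Holway}:
\begin{equation}\label{ES}
v_1\frac{\partial f}{\partial x}=\frac\rho\tau\big(\mathcal M_\nu(f)-f\big),\qquad\tau=\kappa(1-\nu),\quad-\frac12\le\nu<1.
\end{equation}
The fields $\rho$, $U$, $\Theta$ are defined by
\[
(\rho,\ \rho U,\ \rho\Theta+\rho U\otimes U)=\int_{\R^3}(1,\ v,\ v\otimes v)f\,dv,
\]
and $\mathcal M_\nu(f)$ is the Gaussian with mass $\rho$, mean $U$ and covariance
\[
\mathcal T_\nu=\tfrac13(1-\nu)(\operatorname{tr}\Theta)Id+\nu\Theta.
\]
The value $\nu=0$ gives the BGK model \cite{BGK}, and $\nu=-1/2$ gives the Prandtl number $2/3$.

The theory of these problems falls into two parts. For large data, solutions are found by compactness, which says nothing about their number. Ukai \cite{Ukai} treated the BGK model in this way. For the Boltzmann equation, Arkeryd, Cercignani and Illner \cite{ACI} obtained measure solutions with a truncated kernel, and Arkeryd and Nouri \cite{AN1,AN2} obtained $L^1$ solutions. See also \cite{EM} for diffusive walls and \cite{CS} for the evolution problem. Uniqueness, on the other hand, has been proved in perturbative regimes. For a sufficiently rarefied gas we refer to Maslova \cite{Maslova} and Ghomeshi \cite{Gh}, and for flows near equilibrium to \cite{DLY,EGKM}. Bang and Yun \cite{BY}, whose paper is our starting point, solved \eqref{ES}, \eqref{BC} uniquely in a class defined by moment bounds, when $\tau$ is large and the data do not concentrate near $v_1=0$. Brull and Yun \cite{BrY} treated $\nu=-1/2$ and mixed boundary conditions, with constant collision frequency and again for large $\tau$. These works leave open whether uniqueness holds without a smallness assumption.

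Multiple stationary solutions are known in other geometries, at small Knudsen number. Arkeryd and Nouri \cite{AN3} found them between rotating coaxial cylinders with given inflow, and theirs is the closest earlier result. See also \cite{AEMN} for Rayleigh--B\'enard convection and \cite{Sone} for asymptotic and numerical studies of bifurcation. These examples rest on hydrodynamic expansions and involve curvature or gravity. In one dimension, fluid mechanics rather suggests uniqueness. The steady inflow--outflow problem for the isentropic Navier--Stokes equations has exactly one solution \cite{MZ}. For the full polytropic system there is numerical evidence of the same, although bifurcation can occur for other equations of state \cite{BMZ}. The recent non-uniqueness result \cite{OAI} concerns a different question, namely renormalized solutions of the Cauchy problem.

We prove that uniqueness fails for both \eqref{BE} and \eqref{ES}, and that there is no bound on the number of solutions. To our knowledge, these are the first examples of non-uniqueness for the inflow problem in a slab for either equation. No hydrodynamic limit is involved.

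\subsection{Notations}
\begin{itemize}
\item $f_{LR}=f_L1_{v_1>0}+f_R1_{v_1<0}$, $\la v\ra=(1+|v|^2)^{1/2}$ and $e_2=(0,1,0)$.
\item $\eps$ is a small parameter, $\Lambda=|\ln\eps|$ and $W(v)=e^{\eps^2|v|^2}$.
\item For a function of $v$ we write $\|F\|_W=\int W|F|dv$ and $\|F\|_1=\int\la v\ra|F|dv$. Note that $\|F\|_1\le\eps^{-1}\|F\|_W$.
\item For a function of $(x,v)$ we write $f^*(v)=\operatorname{ess\,sup}_x|f(x,v)|$.
\item $C$ and $c$ are positive constants which may change from line to line. Unless we say otherwise, they do not depend on $\eps$.
\end{itemize}

The results are stated in Section 2. In Section 3 we study a system of ordinary differential equations for colliding beams. Section 4 sets up a fixed point problem for \eqref{BE}, and Section 5 provides an invariant set for it. In Section 6 we show that the fixed points follow the beam system, which proves the first theorem. Section 7 treats the ES-BGK model and can be read independently.

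\section{Main results}
\begin{definition}
A \emph{regular solution} of \eqref{BE}, \eqref{BC} or of \eqref{ES}, \eqref{BC} is a measurable function with $0\le f\le Ce^{-c|v|^2}$ for some $C,c>0$ which, for almost every $v$, is Lipschitz in $x$, satisfies \eqref{BC}, and satisfies the equation for almost every $x$. For \eqref{ES} we also require $\rho\ge c$ and $\mathcal T_\nu\ge c\,Id$.
\end{definition}

Regular solutions are in particular mild solutions in the sense of \cite{BY}.

\begin{theorem}\label{T1}
Let $\kappa>0$, $\eta>0$ and $N\ge2$. There exist a non-negative $f^0\in C_c^\infty(\{v_1\ne0\})$ and $\beta>0$ with the following property. For all measurable data with
\begin{equation}\label{nbhd}
f_{LR}\ge0,\qquad|f_{LR}-f^0|\le\beta e^{-|v|^2},
\end{equation}
the Boltzmann problem \eqref{BE}, \eqref{BC} has at least $N$ distinct regular solutions, each satisfying
\begin{equation}\label{thin}
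\frac1\kappa\int_0^1\int_{\R^3}f\,dvdx\le\eta.
\end{equation}
If $f_{LR}$ is continuous on $\{v_1\neq0\}$, then $f$ and $\partial_xf$ are continuous on $[0,1]\times\{v_1\ne0\}$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\kappa>0$ and $-1/2\le\nu<1$.

$(1)$ For every $N\geq 2$ there exist a non-negative $f^0\in C_c^\infty(\{v_1\ne0\})$, even in $v_2$ and $v_3$, and $\beta>0$ such that the ES-BGK problem \eqref{ES}, \eqref{BC} has at least $N$ distinct regular solutions whenever \eqref{nbhd} holds.

$(2)$ There exist $\rho_L,\rho_R,T_L,T_R,w>0$ such that \eqref{ES}, \eqref{BC} has at least two regular solutions for
\[
f_L=\frac{\rho_L}{(2\pi T_L)^{3/2}}e^{-\frac{|v|^2}{2T_L}},\qquad f_R=\frac{\rho_R}{(2\pi T_R)^{3/2}}e^{-\frac{|v-we_2|^2}{2T_R}}.
\]
\end{theorem}

\begin{remark}
(1) The set \eqref{nbhd} contains strictly positive data, for instance finite sums of Maxwellians. The data in Theorem \ref{T2}\,(2) are those of evaporation and condensation between two parallel condensed phases, one of which slides in its own plane.

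\smallskip\noindent(2) The left side of \eqref{thin} is the optical thickness of the slab, so small optical thickness does not imply uniqueness. This is consistent with the results for large $\kappa$, in which the data are fixed first. Our data are dense at grazing velocities.

\smallskip\noindent(3) The datum $f^0$ of Theorem \ref{T2}\,(1) meets all hypotheses of \cite[Theorem 2.2]{BY} other than the largeness of $\tau$. Moreover, \eqref{ES} is invariant under $f\mapsto\lambda^{-2}f(x,v/\lambda)$. Taking $\lambda$ small, we obtain non-uniqueness at any given $\tau$ for data of arbitrarily small mass and energy. This scaling concentrates the data at zero velocity and preserves the quantity $\int|v_1|^{-1}f_{LR}dv$ which enters the threshold in \cite{BY}.

\smallskip\noindent(4) For such data no stationary state attracts all solutions of the evolution problem. We do not determine which of our solutions are stable. Nor do we decide uniqueness for hard spheres with a single Maxwellian at each wall, or for BGK models with constant collision frequency.

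\smallskip\noindent(5) The idea behind Theorem \ref{T1} is as follows. Narrow beams, numbered $0,\dots,n$, enter from the left almost parallel to the wall and scatter each other in a thin layer. One fast beam enters from the right. We prescribe the flux with which it \emph{leaves} the slab and ask what influx this requires. An additional fast particle that penetrates the layer removes a particle of beam $0$, which would otherwise have hit beam $1$. The fast beam then saves one particle, because one collision product fewer crosses the slab. It may save a second, because the spared particle of beam $1$ removes a particle of a later beam that would have met the fast beam. So the required influx can decrease as the outflux increases. With a chain of beams, the second effect changes sign many times.
\end{remark}

\section{The beam system}
Let $a_i>0$, $u_i^0>0$ and distinct $w_i\in\R$ be given for $0\le i\le n$, and put $d_{ij}=|w_i-w_j|$. These are the rescaled normal speeds, the influxes and the tangential velocities of the slow beams. For $q>0$ we consider, on $t\geq0$,
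\begin{equation}\label{ODE}
\begin{gathered}
u_i'=-n_i\Big(\sum_jd_{ij}n_j+z\Big),\qquad z'=z\sum_jn_j,\qquad n_i=\frac{u_i}{a_i},\\
u_i(0)=u_i^0,\qquad z(0)=q.
\end{gathered}
\end{equation}
The solution is positive, $z$ increases and $z+\sum u_i$ decreases. Hence it is global, $u_i\le u_i^0e^{-qt/a_i}$, and the quantities
\[
z_\infty(q)=\lim_{t\to\infty}z(t),\qquad R_{ij}(q)=d_{ij}\int_0^\infty n_in_j\,dt
\]
satisfy
\begin{equation}\label{balance}
z_\infty+2\sum_{i<j}R_{ij}=q+\sum_iu_i^0 .
\end{equation}
We will see that the influx of the fast beam is close to
\begin{equation}\label{H}
H(q,\mu)=z_\infty(q)+\sum_{i<j}R_{ij}(q)\,\theta\Big(\frac\mu{d_{ij}}\Big),\qquad\theta(r)=\int_0^1\big(1-e^{-2r/\xi}\big)d\xi,
\end{equation}
where $\mu$ is the integral of its flux across the slab. The aim of this section is to make $H$ oscillate.

\begin{proposition}\label{osc}
Let $n\ge2$. There exist $a_i,w_i,u_i^0$ as above, $L,J>0$ and $0<q_1<\dots<q_n$ such that, with $\bar z=q_n+\sum_iu_i^0+1$,
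\[
(-1)^{n-l}\big(H(q_l,\mu)-J\big)>0\qquad\text{for all }1\le l\le n,\ \ \mu\in[Lq_1,L\bar z].
\]
\end{proposition}

The proof consists of two successive limits, taken in Lemmas \ref{delta} and \ref{lambda}. Let $\lambda_0=1$ and $\lambda_1,\dots,\lambda_n>0$, and put
\[
S_l(m)=\sum_{i>l}u_i^0e^{-\lambda_im}-qe^m\qquad(0\le l\le n).
\]
Each $S_l$ decreases strictly to $-\infty$. We can therefore define $0=m_{-1}<m_0<\dots<m_n$ by
\begin{equation}\label{ml}
S_l(m_l)=S_l(m_{l-1})-y_l,\qquad y_l=u_l^0e^{-\lambda_lm_{l-1}}.
\end{equation}

\begin{lemma}\label{delta}
Fix $\lambda_i$, $u_i^0$ and $q$, and let $w_i=\delta^{-i}$, $a_i=w_i/\lambda_i$. Then, as $\delta\to0$,
\[
z_\infty(q)\to-S_n(m_n),\qquad R_{01}(q)\to u_1^0-y_1 .
\]
\end{lemma}
\begin{proof}
We use the variable $m=\int_0^t\sum_jn_j$, in which $z=qe^m$. It ranges over $[0,m^\delta)$, and $m^\delta$ is bounded by \eqref{balance}. Put $p_i=n_i/\sum_jn_j$ and extend $u_i$ and $p_i$ by zero to $m\ge m^\delta$. Then
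\[
\frac{du_i}{dm}=-u_i\sum_{j<i}\frac{d_{ij}}{a_i}p_j-p_i\Big(\sum_{j>i}\frac{d_{ij}}{a_j}u_j+qe^m\Big).
\]
For $i<j$ we have
\[
\frac{d_{ij}}{a_j}\to\lambda_j,\qquad u_ip_j=\frac{a_i}{a_j}u_jp_i\to0.
\]
In particular the $u_i$ are uniformly Lipschitz. Along a subsequence, $m^\delta\to m^*$, the $u_i$ converge uniformly, and the $p_i$ converge weakly-$*$ in $L^\infty$. The limits are non-negative, vanish for $m>m^*$, and satisfy almost everywhere
\begin{equation}\label{lim}
\begin{gathered}
\frac{du_i}{dm}=-\lambda_iu_i\sum_{j<i}p_j-p_i\Big(\sum_{j>i}\lambda_ju_j+qe^m\Big),\\
\sum_ip_i=1_{[0,m^*]},\qquad u_ip_j=0\quad(i<j).
\end{gathered}
\end{equation}

Suppose that at $m=m_{l-1}$ we have $u_i=0$ for $i<l$ and $u_i=u_i^0e^{-\lambda_im}$ for $i\ge l$. This is true for $l=0$. For $i<l$ the function $u_i$ stays zero afterwards, so its equation forces $p_i=0$. As long as $u_l>0$, we also have $m<m^*$ and $p_j=0$ for $j>l$, hence $p_l=1$. On this interval \eqref{lim} gives $u_j=u_j^0e^{-\lambda_jm}$ for $j>l$, and $du_l/dm=S_l'$. By \eqref{ml}, $u_l$ first vanishes at $m_l$, and the induction continues.

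After $m_n$ all $u_i$ vanish, and therefore all $p_i$. Thus $m^*=m_n$ and $z_\infty\to qe^{m_n}=-S_n(m_n)$. Finally,
\[
R_{01}=\int\frac{d_{01}}{a_1}u_1p_0\,dm\to\int_0^{m_0}\lambda_1u_1^0e^{-\lambda_1m}dm=u_1^0-y_1 .
\]
These limits do not depend on the subsequence.
\end{proof}

\begin{lemma}\label{lambda}
Fix $\zeta>0$. For large $\lambda$, let
\begin{equation}\label{choice}
\lambda_i=\lambda^{n+1-i},\quad u_i^0=e^{\lambda\lambda_i}\quad(1\le i\le n),\qquad u_0^0=\sum_{i\ge1}u_i^0-(n-1),
\end{equation}
and $q=\zeta e^{-\lambda}$. Then, as $\lambda\to\infty$,
\[
-S_n(m_n)-y_1\to1-F^n(\zeta),
\]
where $F^n$ is the $n$-th iterate of $F(b)=1-|b|$.
\end{lemma}
\begin{proof}
Put $b_l=S_l(m_l)+\zeta-(n-l-1)$. Since $S_0(m_0)=n-1-q$, we have $b_0\to\zeta$. Suppose that $l<n$ and $b_l\to b$. For every fixed $r\in\R$,
\[
S_l\Big(\lambda+\frac r{\lambda_{l+1}}\Big)-S_l(m_l)=\sum_{i>l}e^{-r\lambda_i/\lambda_{l+1}}-\zeta e^{r/\lambda_{l+1}}-S_l(m_l)\to e^{-r}-b.
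\]
Now $S_l$ is decreasing and $y_{l+1}=e^{-\lambda_{l+1}(m_l-\lambda)}$. Hence, for large $\lambda$, we have $y_{l+1}<e^{-r}$ if $e^{-r}>b$, and $y_{l+1}>e^{-r}$ if $e^{-r}<b$. This means that $y_{l+1}\to\max\{b,0\}$. By \eqref{ml},
\[
S_{l+1}(m_{l+1})=S_{l+1}(m_l)-y_{l+1}=S_l(m_l)-2y_{l+1},
\]
so that $b_{l+1}=b_l+1-2y_{l+1}\to F(b)$. We conclude that $y_1\to\zeta$ and $b_n\to F^n(\zeta)$. It remains to note that $-S_n(m_n)=\zeta+1-b_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{osc}]
For an integer $1\le l\le n$ we have $F^j(l)=j-l$ for $1\le j\le l$, and the later iterates alternate between $1$ and $0$. Therefore
\[
1-F^n(l)=\tfrac12+\tfrac12(-1)^{n-l}.
\]
Fix $\lambda$ so large that the error in Lemma \ref{lambda} is less than $1/4$ for $\zeta=1,\dots,n$. Take \eqref{choice}, $q_l=le^{-\lambda}$ and $J=u_1^0+1/2$. This fixes $\bar z$.

Next take $w_i$, $a_i$ as in Lemma \ref{delta}, and $L=\delta^{-3/2}$. We have $d_{01}\le\delta^{-1}$, while $d_{ij}\ge\delta^{-2}(1-\delta)$ for all other pairs $i<j$. So, as $\delta\to0$, $\theta(\mu/d_{01})\to1$ and the other $\theta(\mu/d_{ij})$ tend to $0$, uniformly for $\mu\in[Lq_1,L\bar z]$. The $R_{ij}$ are bounded by \eqref{balance}. Hence $H-z_\infty-R_{01}\to0$, and Lemma \ref{delta} gives $(-1)^{n-l}(H(q_l,\mu)-J)>1/8$ for small $\delta$.
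\end{proof}

\section{Fixed point set-up}
Let $n=N+1$. In Sections 4--6 the parameters of Proposition \ref{osc} are fixed, and constants may depend on them. We work with \eqref{BE} for $\kappa=1$ on the interval $[0,L]$, and rescale at the end.

Let $D_i$ and $D$ be the balls of radius $\eps^2$ centered at
\[
(\eps a_i,w_i,0)\quad(0\le i\le n)\qquad\text{and}\qquad(-1,\eps^{-1},0),
\]
respectively. For small $\eps$ they are disjoint and stay away from $\{v_1=0\}$. We call $f_{LR}$ \emph{admissible} if $e^{|v|^2}f_{LR}$ is bounded and
\begin{equation}\label{data}
f_{LR}=\sum_i\frac{u_i^0}{a_i}\varphi_i+\eps J\varphi+f^{\rm r},
\end{equation}
where $\varphi_i,\varphi,f^{\rm r}\ge0$, the functions $\varphi_i$ and $\varphi$ vanish outside $D_i$ and $D$, and
\[
\Big|\int\varphi_idv-1\Big|\le\eps,\qquad\Big|\int\varphi\,dv-1\Big|\le\eps,\qquad\|f^{\rm r}\|_W\le\eps^2 .
\]
The constants $C,c$ and all smallness conditions on $\eps$ are uniform over admissible data.

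Given $f\ge0$ with $\|f^*\|_W<\infty$, we define for $v_1>0$
\[
E_f(x,v)=e^{-\frac1{|v_1|}\int_0^x\sigma_f},\qquad\G_fS(x,v)=\frac1{|v_1|}\int_0^xe^{-\frac1{|v_1|}\int_y^x\sigma_f}S(y,v)dy.
\]
For $v_1<0$ we replace $\int_0^x$ and $\int_y^x$ by $\int_x^L$ and $\int_x^y$. The boundary value problem then reads
\begin{equation}\label{mild}
f=f_{LR}E_f+\G_fQ^+(f,f).
\end{equation}
We modify it so that the outflux of the fast beam is prescribed in place of its influx. Let $c_0=q_1/(4\bar z)$. For $q\in[q_1,q_n]$ we set
\[
\Phi(f,q)=h+k+g,
\]
where
\begin{equation}\label{Phi}
\begin{gathered}
h=\sum_ih_i,\qquad h_i=\frac{u_i^0}{a_i}\varphi_iE_f,\qquad k=\eps s\varphi\max\{E_f,c_0\},\\
g=f^{\rm r}E_f+\G_fQ^+(f,f),
\end{gathered}
\end{equation}
and the number $s=s(f,q)$ is determined by
\begin{equation}\label{s}
\int|v_1|k(0,v)dv=\eps q.
\end{equation}
A fixed point $f=\Phi(f,q)$ solves \eqref{mild} provided that $s=J$ and $E_f\ge c_0$ on $[0,L]\times D$.

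Since $1/2\le\int|v_1|\varphi\,dv\le2$, we always have $q_1/2\le s\le2q_n/c_0$, and hence
\begin{equation}\label{kpm}
k_-:=\tfrac12\eps c_0q_1\varphi\le k\le k_+:=2\eps c_0^{-1}q_n\varphi.
\end{equation}
If $f\ge k_-$, then $\sigma_f\ge c$ on each $D_i$, because the distance from $D_i$ to $D$ is at least $1/(2\eps)$. As $v_1\le C\eps$ on $D_i$, there is $c_1>0$, independent of $\eps$, such that
\begin{equation}\label{hp}
h\le h_+:=e^{-c_1x/\eps}\sum_i\frac{u_i^0}{a_i}\varphi_i.
\end{equation}

We record two lemmas on the gain term. The first is classical and goes back to Carleman \cite{Carleman}. For $F\geq0$, let $[F]$ be the least constant such that
\[
\int F(v)\chi(v\cdot e)dv\le[F]\int_\R\chi,\qquad\int\frac{F(v)}{|v-u|}dv\le[F]
\]
for all unit vectors $e$, all $\chi\ge0$ and all $u\in\R^3$.

\begin{lemma}\label{carl}
Let $I$ be the interval of length $|v-v_*|$ centered at $\frac12(v+v_*)\cdot e$. Then
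\begin{equation}\label{arch}
|v-v_*|\int_{\mathbb S^2}\chi(v'\cdot e)d\omega=\int_I\chi.
\end{equation}
Moreover, for integrable $F\ge0$,
\[
[Q^+(F,F)]\le2\|F\|_{L^1}^2,\qquad\|Q^+(F,F)\|_{L^\infty}\le C[F]^2.
\]
\end{lemma}
\begin{proof}
The variable $\omega\cdot e$ is uniformly distributed on $[-1,1]$, which gives \eqref{arch}. By Newton's theorem, $|v-v_*|\int|v'-u|^{-1}d\omega\le2$. These two facts give the first inequality. The second follows from Carleman's representation
\begin{equation}\label{rep}
Q^+(F_1,F_2)(v)=C\int_{\R^3}\frac{F_1(u)}{|v-u|}\int_{v+(v-u)^\perp}F_2\,dA\,du,
\end{equation}
first for mollifications of $F$, and then for $F$ by Fatou's lemma in \eqref{Q}.
\end{proof}

The second lemma says that the singularity at $v_1=0$ costs only a logarithm. Logarithmic bounds of this kind appear in \cite{BY,Gh,Maslova}, and the device of placing the supremum in $x$ inside the velocity integral is taken from \cite{Maslova}. We need a version that is uniform in $\eps$. Put $V=(|v|^2+|v_*|^2)^{1/2}$ and
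\[
B_\psi(F_1,F_2)=\iint\psi(V)F_1(v)F_2(v_*)dvdv_*.
\]

\begin{lemma}\label{gain}
Let $\psi(r)=\la r\ra$ or $\psi(r)=e^{\eps^2r^2}$. If $f\ge k_-$ and $f_1,f_2\ge0$, then
\[
\int\psi(|v|)\big(\G_fQ^+(f_1,f_2)\big)^*dv\le C\Lambda\int_0^LB_\psi\big(f_1(x),f_2(x)\big)dx+C\eps^2B_\psi(f_1^*,f_2^*).
\]
In addition, $(\G_fS)^*\le C\eps^{-3}S^*$ for every $S\geq0$.
\end{lemma}
\begin{proof}
Let $\Gamma=\{|v_1|\le\eps^3\la\eps v\ra\}$, and take $v\in\Gamma$, $v_*\in D$. If $\eps|v|\le2$, the first components give $|v-v_*|\ge1/2$. If $\eps|v|>2$, then $|v-v_*|\ge|v|/4$. Thus $\sigma_f\ge c\eps\la\eps v\ra$ on $\Gamma$, and
\begin{equation}\label{point}
(\G_fS)^*\le\frac{1_{\Gamma^c}}{|v_1|}\int_0^LS(y,v)dy+\frac{C1_\Gamma}{\eps\la\eps v\ra}S^*.
\end{equation}
This implies the last assertion.

Put $Y=\la\eps V\ra$. Conservation of energy gives $|v'|\le V\le Y/\eps$. Since $\psi(r)/\la\eps r\ra$ is non-decreasing, we have $\psi(|v'|)\le\psi(V)\la\eps v'\ra/Y$. Therefore
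\begin{align*}
\frac{1_{\Gamma^c}(v')\psi(|v'|)}{|v_1'|}&\le\psi(V)\min\Big\{\frac1{\eps^3Y},\frac1{|v_1'|}\Big\}1_{|v_1'|\le Y/\eps},\\
\frac{1_\Gamma(v')\psi(|v'|)}{\eps\la\eps v'\ra}&\le\frac{\psi(V)}{\eps Y}1_{|v_1'|\le\eps^3Y}.
\end{align*}
The integrals of the right sides over $v_1'\in\R$ are $2(1+4\Lambda)\psi(V)$ and $2\eps^2\psi(V)$. We conclude from \eqref{point}, \eqref{Q}, \eqref{arch} and the inequality $Q^+(f_1,f_2)^*\le Q^+(f_1^*,f_2^*)$.
\end{proof}

We will use that $B_\psi(F_1,F_2)=\|F_1\|_W\|F_2\|_W$ for the Gaussian weight, and that $B_\psi(F,F)\le2\|F\|_1\|F\|_W$ for $\psi(r)=\la r\ra$.

\section{$\Phi$ maps $\Omega$ into itself}
Write $\hat f=\big((f-h_+-k_+)_+\big)^*$. Given $K_1,K_2,K_3>0$, let $\Omega$ be the set of $f\in L^2([0,L]\times\R^3)$ with the following properties:
\begin{itemize}
\item $(\mathcal A)$\quad $f\ge k_-$, \ $\|\hat f\|_W\le\eps^{3/4}$ \ and \ $\|\hat f\|_1\le\eps^{1/2}$;
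\item $(\mathcal B)$\quad $[Wf^*]\le K_1$;
\item $(\mathcal C)$\quad $Wf\le K_2$ \ and \ $W|v_1\partial_xf|\le K_3\la v\ra$.
\end{itemize}

\begin{proposition}\label{inv}
Let $\eps$ be small and $f_{LR}$ admissible. There are $K_1,K_2,K_3$, depending on $\eps$ and $f_{LR}$, such that $\Omega$ is non-empty, convex and weakly compact in $L^2$, and $\Phi$ maps $\Omega\times[q_1,q_n]$ into $\Omega$. Both $\Phi$ and $s$ are continuous when $\Omega$ carries the weak topology.
\end{proposition}

The proof is split into Lemmas \ref{LA}, \ref{LBC} and \ref{cont}.

\begin{lemma}\label{LA}
Let $\eps$ be small and let $f$ satisfy $(\mathcal A)$. Then
\begin{equation}\label{gsmall}
\|g^*\|_W\le\eps^{3/4},\qquad\|g^*\|_1\le\eps^{1/2},
\end{equation}
and $\Phi(f,q)$ satisfies $(\mathcal A)$.
\end{lemma}
\begin{proof}
We have $\|k_+\|_W\le C\eps$ and $\|k_+\|_1\le C$. Since $f\le h_++k_++\hat f$, it follows that
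\begin{equation}\label{fb}
\|f(x)\|_W\le C\big(e^{-c_1x/\eps}+\eps^{3/4}\big),\qquad\|f^*\|_W+\|f^*\|_1\le C.
\end{equation}
Lemma \ref{gain} then gives
\begin{align*}
\|g^*\|_W&\le\eps^2+C\Lambda(\eps+\eps^{3/2})+C\eps^2,\\
\|g^*\|_1&\le\eps+C\Lambda\eps^{3/4}+C\eps^2,
\end{align*}
which is \eqref{gsmall} for small $\eps$. By \eqref{kpm} and \eqref{hp}, $k_-\le\Phi(f,q)\le h_++k_++g^*$.
\end{proof}

\begin{lemma}\label{LBC}
The constants $K_i$ can be chosen so that, for all $q\in[q_1,q_n]$, property $(\mathcal A)$ for $f$ implies $(\mathcal B)$ for $\Phi(f,q)$, and properties $(\mathcal A)$, $(\mathcal B)$ for $f$ imply $(\mathcal C)$ for $\Phi(f,q)$.
\end{lemma}
\begin{proof}
Conservation of energy gives $WQ^+(F,F)\le Q^+(WF,WF)$. So, by the last assertion of Lemma \ref{gain},
\[
W\Phi(f,q)^*\le CWf_{LR}+C\eps^{-3}Q^+(Wf^*,Wf^*).
\]
The function $Wf_{LR}$ has a Gaussian bound. Hence the first inequality of Lemma \ref{carl} and \eqref{fb} provide $K_1$, and the second inequality then provides $K_2$. Finally, $K_3$ comes from
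\[
|v_1\partial_x\Phi|\le\sigma_f\Phi+Q^+(f,f),\qquad\sigma_f\le C\la v\ra,\qquad WQ^+(f,f)\le CK_1^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{cont}
Let $f_j,f\in\Omega$ with $f_j\rightharpoonup f$, and let $q^j\to q$ in $[q_1,q_n]$. Then $s(f_j,q^j)\to s(f,q)$ and $\Phi(f_j,q^j)\rightharpoonup\Phi(f,q)$.
\end{lemma}
\begin{proof}
For $\chi\in C_c(\{v_1\ne0\})$, the functions $x\mapsto\int f_j\chi\,dv$ are uniformly Lipschitz by $(\mathcal C)$. Hence $f_j(x,\cdot)\rightharpoonup f(x,\cdot)$ for every $x$. By the Gaussian bound, $f_j(x,v)f_j(x,v_*)$ then converges against every function of $(v,v_*)$ of polynomial growth. It follows that $\sigma_{f_j}\to\sigma_f$ pointwise and locally boundedly, and that $Q^+(f_j,f_j)\rightharpoonup Q^+(f,f)$ in $L^2$. In particular $E_{f_j}\to E_f$ pointwise, which settles $s$, $h$, $k$ and $f^{\rm r}E_f$.

For $\chi\in C_c([0,L]\times\{v_1\ne0\})$, the transposed operators satisfy $\G_{f_j}^\top\chi\to\G_f^\top\chi$ strongly in $L^2$, by dominated convergence. This gives the weak convergence of $\G_{f_j}Q^+(f_j,f_j)$.
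\end{proof}

\begin{proof}[Proof of Proposition \ref{inv}]
Invariance follows from Lemmas \ref{LA} and \ref{LBC}. These also show that $\Phi(\Phi(k_-,q),q)\in\Omega$, since $k_-$ satisfies $(\mathcal A)$. The set $\Omega$ is convex and bounded. If $f_j\to f$ almost everywhere, then $f^*\le\liminf f_j^*$ and $\hat f\le\liminf\hat f_j$, so $\Omega$ is closed by Fatou's lemma. It is therefore weakly compact and weakly metrizable, and Lemma \ref{cont} gives the continuity.
\end{proof}

\section{Fixed points of $\Phi$ follow the beam system}
The last ingredient for Theorem \ref{T1} is the following.

\begin{proposition}\label{asym}
Let $\eps$ be sufficiently small. Let $f_{LR}$ be admissible, $q\in[q_1,q_n]$ and $f=\Phi(f,q)\in\Omega$. Then $E_f>c_0$ on $[0,L]\times D$. Moreover, if $q=q_l$, then
\[
(-1)^{n-l}\big(s(f,q)-J\big)>0.
\]
\end{proposition}

We prove it in Lemmas \ref{trunc}, \ref{layer} and \ref{bulk}. None of the estimates involves the $K_i$. Write $f=h+k+g$ as in \eqref{Phi}, and split $g=g_1+g_2$, where
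\[
g_1=\G_fQ^+(h,h),\qquad g_2=f^{\rm r}E_f+\G_f\big(Q^+(k+g,f)+Q^+(h,k+g)\big).
\]
Let
\[
Z(x)=\frac1\eps\int|v_1|k(x,v)dv.
\]
This function is non-decreasing and bounded, with $Z(0)=q$ and $Z(L)=s(1+O(\eps))$. From the position of $D$ and from \eqref{gsmall}, we have $\sigma_k\le CW$ everywhere, and
\begin{equation}\label{freq}
\sigma_k(x,v)=Z(x)+O(\eps),\qquad\sigma_g(x,v)=O(\eps^{1/2})\qquad\text{for bounded }v.
\end{equation}
In this section, $\iint$ denotes integration over $[0,L]\times\R^3$.

\begin{lemma}\label{trunc}
For small $\eps$ we have $Z\le\bar z$, $E_f>c_0$ on $[0,L]\times D$, and
\begin{equation}\label{ZL}
Z(L)-q=\frac1\eps\iint\sigma_kh+\frac1\eps\iint\sigma_kg_1+O(\Lambda\eps^{1/2}).
\end{equation}
\end{lemma}
\begin{proof}
By the definition of $k$ and the symmetry of $|v-v_*|$,
\begin{equation}\label{Zp}
\eps Z'\le\int\sigma_fk\,dv=\int\sigma_kf\,dv,
\end{equation}
with equality if $E_f>c_0$ on $[0,L]\times D$. We have $\|(k+g)^*\|_W\le C\eps^{3/4}$ by \eqref{gsmall}, and $\int_0^L\|f\|_Wdx\le C\eps^{3/4}$ by \eqref{fb}. So Lemma \ref{gain} gives
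\[
\iint\sigma_kg_2\le C\|g_2^*\|_W\le C\Lambda\eps^{3/2}.
\]
Also $\iint\sigma_kk\le C\eps^4$, since $D$ has radius $\eps^2$. Thus \eqref{ZL} holds with $\le$ in place of equality.

For $S\ge0$ we have $\iint\sigma_f\G_fS\le\iint S$. Hence $\iint\sigma_kg_1\le\iint Q^+(h,h)=\iint\sigma_hh$, and
\[
\iint\sigma_k(h+g_1)\le\iint\sigma_fh\le\int v_1h(0,v)dv=\eps\sum_iu_i^0+O(\eps^2).
\]
It follows that $Z(L)\le\bar z$ for small $\eps$.

On $D$ we have $\sigma_f\le C/\eps$ and $|\nabla_v\sigma_f|\le C$, by \eqref{fb}. So the oscillation of $\ln E_f(0,\cdot)$ on $D$ is $O(\eps)$. If $E_f(0,v)\le c_0$ at some point of $D$, then $E_f(0,\cdot)\le2c_0$ on all of $D$, and
\[
q=Z(0)\le2c_0Z(L)\le2c_0\bar z=q_1/2.
\]
This is impossible. Hence $E_f(x,v)\ge E_f(0,v)>c_0$ on $[0,L]\times D$, and equality holds in \eqref{Zp} and \eqref{ZL}.
\end{proof}

In the next two lemmas we fix $q$ and consider any sequence $\eps\to0$, with admissible data and corresponding fixed points. Passing to a subsequence, we may assume that
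\begin{equation}\label{mu}
\int_0^LZ\,dx\to\mu\in[Lq_1,L\bar z].
\end{equation}

\begin{lemma}\label{layer}
The functions $n_i^\eps(t)=\int h_i(\eps t,v)dv$ and $z^\eps(t)=Z(\eps t)$ converge locally uniformly to the functions $n_i$ and $z$ of \eqref{ODE}, and
\[
\frac1\eps\iint\sigma_kh\to z_\infty(q)-q.
\]
\end{lemma}
\begin{proof}
Put $u_i^\eps(t)=\eps^{-1}\int v_1h_i(\eps t,v)dv=a_in_i^\eps(t)(1+O(\eps))$. All these functions are bounded. On $D_i$ we have $\sigma_h=\sum_jd_{ij}n_j^\eps+O(\eps)$. Together with \eqref{freq}, this gives
\[
(u_i^\eps)'=-\int\sigma_fh_i\,dv=-n_i^\eps\Big(\sum_jd_{ij}n_j^\eps+z^\eps\Big)+O(\eps^{1/2}).
\]
The equality in \eqref{Zp} gives
\[
(z^\eps)'=\int\sigma_kh\,dv+O\big(\|k+g\|_W\big)=z^\eps\sum_jn_j^\eps+O(\eps^{3/4}).
\]
Since $u_i^\eps(0)\to u_i^0$ and $z^\eps(0)=q$, Gronwall's lemma yields the locally uniform convergence. By \eqref{hp}, $n_i^\eps\le Ce^{-c_1t}$. Dominated convergence then shows that
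\[
\frac1\eps\iint\sigma_kh=\int_0^{L/\eps}\big(z^\eps+O(\eps)\big)\sum_jn_j^\eps\,dt\to\int_0^\infty z\sum_jn_j\,dt=z_\infty(q)-q.\qedhere
\]
\end{proof}

\begin{lemma}\label{bulk}
We have
\[
\frac1\eps\iint\sigma_kg_1\to\sum_{i<j}R_{ij}(q)\,\theta\Big(\frac\mu{d_{ij}}\Big).
\]
\end{lemma}
\begin{proof}
By Fubini's theorem,
\begin{equation}\label{dual}
\frac1\eps\iint\sigma_kg_1=\int_0^{L/\eps}\int Q^+(h,h)(\eps t,v)P(\eps t,v)\,dvdt,
\end{equation}
where
\[
P(y,v)=\int_y^L\frac{\sigma_k(x,v)}{|v_1|}e^{-\frac1{|v_1|}\int_y^x\sigma_f}dx\qquad(v_1>0).
\]
For $v_1<0$ the integrals are over $(0,y)$ and $(x,y)$ instead. Since $\sigma_k\le\sigma_f$, we have $0\le P\le1$.

The function $Q^+(h,h)$ is supported in a fixed ball. On that ball, \eqref{freq} and \eqref{hp} give
\[
\int_0^L\big(|\sigma_f-Z|+|\sigma_k-Z|\big)dx=O(\eps^{1/2}).
\]
So for every $\xi_0>0$ and every $t$, we obtain from \eqref{mu} that
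\[
P(\eps t,v)\to\big(1-e^{-\mu/v_1}\big)1_{v_1>0}
\]
uniformly on the part of the ball where $|v_1|\ge\xi_0$. By \eqref{arch}, the mass of $Q^+(h,h)(\eps t,\cdot)$ in $\{|v_1|<\xi_0\}$ is at most $C\xi_0$. We may therefore replace $P$ by its limit in the inner integral of \eqref{dual}.

For $v\in D_i$, $v_*\in D_j$ and $e=(1,0,0)$, the interval in \eqref{arch} has center $O(\eps)$ and length $d_{ij}+O(\eps)$. Hence the inner integral converges to
\[
\sum_{i\neq j}n_in_j\int_0^{d_{ij}/2}\big(1-e^{-\mu/\xi}\big)d\xi=\sum_{i<j}d_{ij}n_in_j\,\theta\Big(\frac\mu{d_{ij}}\Big).
\]
It is bounded by $Ce^{-2c_1t}$, so we can integrate in $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{asym}]
The first assertion is part of Lemma \ref{trunc}. Suppose that the second fails for some $l$ along a sequence $\eps\to0$. By \eqref{ZL} and Lemmas \ref{layer} and \ref{bulk}, we have $s\to H(q_l,\mu)$ along a subsequence, with $\mu\in[Lq_1,L\bar z]$. This contradicts Proposition \ref{osc}.
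\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $\eps$ so small that Propositions \ref{inv} and \ref{asym} apply, and let $f_{LR}$ be admissible. For $1\le l\le n-1=N$, let $\Pi_l$ be the projection of $\R$ onto $[q_l,q_{l+1}]$. By the Schauder--Tychonoff theorem, the map
\[
(f,q)\mapsto\Big(\Phi(f,q),\ \Pi_l\big(q+(-1)^{n-l}(s(f,q)-J)\big)\Big)
\]
has a fixed point $(f,q)$ in $\Omega\times[q_l,q_{l+1}]$. By Proposition \ref{asym}, the increment $(-1)^{n-l}(s-J)$ is positive if $q=q_l$ and negative if $q=q_{l+1}$. Neither can happen at a fixed point. Hence $q_l<q<q_{l+1}$, and so $s=J$. Since also $E_f>c_0$ on $[0,L]\times D$, the function $f$ solves \eqref{mild}. By $(\mathcal C)$ it is a regular solution. The identity \eqref{s} now reads
\[
q=J\int|v_1|\varphi(v)E_f(0,v)dv,
\]
so $f$ determines $q$. The $N$ solutions are therefore distinct.

Take the datum \eqref{data} with $f^{\rm r}=0$ and with smooth $\varphi_i$, $\varphi$ of integral one. Every non-negative function that differs from it by at most a sufficiently small multiple of $e^{-|v|^2}$ is admissible, as we see by splitting it into its restrictions to the balls and the rest.

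The function $\tilde f(x,v)=\kappa Lf(Lx,v)$ solves \eqref{BE} on $[0,1]$ with data $\kappa Lf_{LR}$. By \eqref{fb},
\[
\frac1\kappa\int_0^1\int\tilde f\,dvdx=\iint f\le C\eps^{3/4},
\]
which is at most $\eta$ if $\eps$ is small enough.

It remains to check the continuity. On a set of functions with a common Gaussian bound, $F\mapsto Q^+(F,F)$ is continuous from $L^1$ to $L^\infty$. This follows from \eqref{rep} and the identity $Q^+(F,F)-Q^+(G,G)=Q^+(F-G,F+G)$. Moreover $Q^+(F,F)$ is continuous when $F\in C_c$, and $x\mapsto f(x,\cdot)$ is continuous in $L^1$ by $(\mathcal C)$. So $Q^+(f,f)$ and $\sigma_f$ are continuous in $(x,v)$, and the last assertion follows from \eqref{mild}.
\end{proof}

\section{The ellipsoidal BGK model}
We use the classical change to the mass variable (see for example \cite{AN2}). Suppose that $f$ is a regular solution of
\begin{equation}\label{ESy}
v_1\partial_yf=\mathcal M_\nu(f)-f,\qquad0\le y\le m,
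\end{equation}
with inflow $f_{LR}$, and let $\ell_*=\int_0^m\rho^{-1}dy$. With $x=\ell_*^{-1}\int_0^y\rho^{-1}$, the function $\tau\ell_*f$ is a regular solution of \eqref{ES} with inflow $\tau\ell_*f_{LR}$ and total mass $\tau m$. It therefore suffices to find solutions of \eqref{ESy} with the same inflow and the same $\ell_*$, but with different $m$.

We let a cold, dense gas enter from the left, and a dilute, energetic one from the right. The second heats the first. When $m$ grows, less energy reaches the left wall. The scattered particles are then slower and the density in the slab is higher, so that $\ell_*$ can decrease.

Let $A_L,A_R\ge0$ have positive mass, vanish outside $\{v_1>0\}$ and $\{v_1<0\}$ respectively, and be bounded by a multiple of $e^{-|v|^2}$. For $p\in[0,1]$ put
\[
f^\eps(v)=\eps^{-3}A_L(v/\eps)+\eps^4\big\{pA_R(v-\eps^{-3}e_2)+(1-p)A_R(v+\eps^{-3}e_2)\big\},
\]
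and
\[
\alpha(t)=\int e^{-t/|v_1|}A_Ldv,\qquad\mathcal E(t)=\int e^{-t/|v_1|}A_Rdv,\qquad\Psi(m)=m\sqrt{\mathcal E(m)}.
\]
The functions $\alpha$ and $\mathcal E$ are continuous, positive and decreasing on $[0,\infty)$, and decay faster than any power. In particular, $\Psi$ tends to zero at $0$ and at $\infty$.

\begin{proposition}\label{ESprop}
There is $K_0\geq1$, depending only on $\nu$ and $A_L$, with the following property. Let $0<m'<m''$ and $\ell>0$. Suppose that one of $\Psi(m')$, $\Psi(m'')$ is larger than $K_0\ell$ and the other is smaller than $\ell/K_0$. If $\eps$ is small, $f_{LR}\ge0$ and $|f_{LR}-f^\eps|\le\eps^4e^{-|v|^2}$, then for some $m\in(m',m'')$ the problem \eqref{ESy} has a regular solution with
\[
\int_0^m\frac{dy}\rho=\frac\ell{\eps^2\Lambda}.
\]
\end{proposition}
\begin{proof}
In this proof $C$ and $c$ depend only on $\nu$ and $A_L$. The constants in $O(\cdot)$ and the smallness of $\eps$ may also depend on $A_R$, $m'$ and $m''$.

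\smallskip\noindent(a) \emph{The solution map.} Let $\mathcal X$ be the closed convex set of continuous functions $X=(r,j,P)$ on $[0,1]$, with $r\in\R$, $j\in\R^3$ and $P$ a symmetric $3\times3$ matrix, such that
\[
\eps^2\le r\le\eps^{3/2},\qquad|j|\le\eps^{1/2},\qquad|P|\le\eps^{-1},\qquad\begin{pmatrix}r&j^\top\\ j&P\end{pmatrix}\ge0.
\]
For $X\in\mathcal X$ and $m\in[m',m'']$ we put
\[
f^{\rm in}=e^{-y/|v_1|}f_L1_{v_1>0}+e^{-(m-y)/|v_1|}f_R1_{v_1<0},
\]
and define fields on $[0,m]$ by
\[
(\rho,\ \rho U,\ \rho\Theta+\rho U\otimes U)(y)=\int(1,\ v,\ v\otimes v)f^{\rm in}dv+X(y/m).
\]
The $4\times4$ matrix of these moments dominates that of $e^{-m''/|v_1|}f_{LR}$, which is positive definite. So, for fixed $\eps$ and $f_{LR}$, the matrix $\Theta$ is positive definite uniformly in $X$, $m$ and $y$. The same holds for $\mathcal T_\nu$. Indeed, each of its eigenvalues is a convex combination of those of $\Theta$, with weights $\frac{1+2\nu}3,\frac{1-\nu}3,\frac{1-\nu}3$.

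Let $\mathcal M$ be the Gaussian with parameters $\rho,U,\mathcal T_\nu$. Let $g$ solve $v_1\partial_yg+g=\mathcal M$ with zero inflow, and define $\tilde X(y/m)=\int(1,v,v\otimes v)g\,dv$. For fixed $\eps$ and $f_{LR}$, the functions $\mathcal M$, $g$ and $v_1\partial_yg$ have a common Gaussian bound. Hence $(X,m)\mapsto\tilde X$ is continuous and has equicontinuous range. If $\tilde X=X$, then $f^{\rm in}+g$ is a regular solution of \eqref{ESy}.

\smallskip\noindent(b) \emph{The Gaussian.} From the form of $f^\eps$, we have $\rho\ge r\ge\eps^2$ and
\begin{equation}\label{rho}
\begin{gathered}
\rho=\alpha(y/\eps)+r+O(\eps^4),\qquad|\rho U|\le2\eps^{1/2},\\
\rho\Theta=\eps^{-2}\mathcal E(m-y)\,e_2\otimes e_2+O(\eps^{-1}).
\end{gathered}
\end{equation}
Here we used $\rho|U|^2\le4/\eps$. Define $\vartheta>0$ by $\vartheta^2=\mathcal E(m-y)/(\eps^2\rho)$. For small $\eps$ we obtain $m''\eps^{-1/2}\le\vartheta\le\eps^{-3}$, $|U|\le\vartheta$, and
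\[
\mathcal T_\nu=\vartheta^2\Big\{\operatorname{diag}\Big(\frac{1-\nu}3,\frac{1+2\nu}3,\frac{1-\nu}3\Big)+O(\eps)\Big\}.
\]
Thus the $v_1$-marginal of $\mathcal M$ has variance comparable to $\vartheta^2$. Given $v_1$, the pair $(v_2,v_3)$ is Gaussian, with mean bounded by $C(\vartheta+|v_1|)$ and covariance bounded by $C\vartheta^2$. Consequently,
\begin{align*}
\int_{\R^2}|v|^i\mathcal M\,dv_2dv_3&\le C\rho\vartheta^{i-1}e^{-cv_1^2/\vartheta^2}&&(i=0,1,2),\\
\int_{\R^2}\mathcal M\,dv_2dv_3&\ge c\rho\vartheta^{-1}&&(|v_1|\le\vartheta).
\end{align*}

\smallskip\noindent(c) \emph{The moments of $g$.} For $0<d\le m''$, splitting the integrals at $\xi=d$ and $\xi=\vartheta$ gives
\[
\int_0^\infty e^{-d/\xi-c\xi^2/\vartheta^2}\frac{d\xi}\xi\le C(\Lambda+|\ln d|),\qquad\int_0^\vartheta e^{-d/\xi}\frac{d\xi}\xi\ge c\Lambda.
\]
We insert these bounds, with $d=|y-y'|$, into Duhamel's formula for $g$ and find
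\begin{equation}\label{gmom}
\begin{split}
\int|v|^ig(y,v)dv&\le C\int_0^m(\rho\vartheta^{i-1})(y')\big(\Lambda+\big|\ln|y-y'|\big|\big)dy',\\
\int g(y,v)dv&\ge c\Lambda\int_0^m(\rho\vartheta^{-1})(y')dy'.
\end{split}
\end{equation}
Note that $\rho\vartheta^{i-1}=\eps^{1-i}\mathcal E(m-y')^{(i-1)/2}\rho^{(3-i)/2}$ and $\rho\le\alpha(y'/\eps)+2\eps^{3/2}$. Treating the region $|y-y'|<\eps$ separately, we get for $\gamma\in\{\frac12,1,\frac32\}$
\[
\int_0^m\rho^\gamma\big(\Lambda+\big|\ln|y-y'|\big|\big)dy'\le C\eps\Lambda+O(\eps^{3\gamma/2}\Lambda).
\]
For the upper bound with $i=0$ we use $\mathcal E(m-y')\ge\mathcal E(m)$. For the lower bound we keep only $0<y'<\eps$, where $\rho\ge\alpha(1)$ and $\mathcal E(m-y')\le2\mathcal E(m)$. For small $\eps$, \eqref{gmom} then gives
\begin{equation}\label{gtwo}
\frac{c\,\eps^2\Lambda}{\sqrt{\mathcal E(m)}}\le\int g\,dv\le\frac{C\eps^2\Lambda}{\sqrt{\mathcal E(m)}},
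\end{equation}
together with
\[
\int|v|g\,dv=O(\eps\Lambda),\qquad\int|v|^2g\,dv=O(\eps^{-1/4}\Lambda).
\]
Since $g\ge0$ and $\Lambda\to\infty$, it follows that $\tilde X\in\mathcal X$ for small $\eps$.

\smallskip\noindent(d) \emph{Conclusion.} Put $I(X,m)=\eps^2\Lambda\int_0^m\rho^{-1}dy$, and suppose that $\tilde X=X$. Then $\rho\ge\int g\,dv$ everywhere, and $\rho=\int g\,dv+O(\eps^4)$ for $y\ge m/2$, by \eqref{rho}. So \eqref{gtwo} yields $K_0$, depending only on $\nu$ and $A_L$, such that
\begin{equation}\label{Ibound}
K_0^{-1}\Psi(m)\le I(X,m)\le K_0\Psi(m).
\end{equation}
Let $\Pi$ be the projection onto $[m',m'']$. By Schauder's theorem, the map
\[
(X,m)\mapsto\Big(\tilde X,\ \Pi\big(m\pm(I(X,m)-\ell)\big)\Big)
\]
has a fixed point in $\mathcal X\times[m',m'']$. We take the plus sign if $\Psi(m')>K_0\ell$ and the minus sign otherwise. Then \eqref{Ibound} excludes $m=m'$ and $m=m''$. Hence $m'<m<m''$ and $I(X,m)=\ell$.
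\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(1) Take $p=1/2$. Choose non-negative, non-zero functions $A_L\in C_c^\infty(\{v_1>0\})$ and $A\in C_c^\infty(\{v_1<0\})$, both even in $v_2$ and $v_3$. Let $\Psi_A$ be the function $\Psi$ associated with $A$. For $K>1$ we set
\[
A_R(v)=\sum_{i=0}^NK^{-6i}A(K^{-2i}v_1,v_2,v_3),\qquad\text{so that}\qquad\Psi(m)^2=\sum_{i=0}^N\Psi_A(K^{-2i}m)^2.
\]
Let $0\le l\le N$. If $l$ is even, then $\Psi(K^l)\ge\Psi_A(1)$. If $l$ is odd, then $\Psi(K^l)\to0$ as $K\to\infty$. Put $\ell=\Psi_A(1)/(2K_0)$ and recall that $K_0$ does not depend on $A_R$. For large $K$, Proposition \ref{ESprop} applies to each of the $N$ intervals $(K^l,K^{l+1})$, $0\le l<N$, with the same $\ell$ and the same small $\eps$.

The change of variables at the beginning of this section, with $\ell_*=\ell/(\eps^2\Lambda)$, gives $N$ solutions of \eqref{ES} with the same inflow and different masses. This proves the claim with $f^0=\tau\ell_*f^\eps$ and $\beta=\tau\ell_*\eps^4$.

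(2) Take $p=1$, $A_L=e^{-|v|^2}1_{v_1>0}$, $A_R=e^{-|v|^2}1_{v_1<0}$ and $\ell=\Psi(1)/(2K_0)$. Proposition \ref{ESprop} applies to $(m',1)$ and to $(1,m'')$ when $m'$ is small and $m''$ is large. We obtain two solutions with different masses and the same inflow $\tau\ell_*f^\eps$, which has the required form.
\end{proof}

\end{document}
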